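\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Diff}{\mathrm{Diff}^{+}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Th}{\Theta}
\newcommand{\pis}[1]{\pi_{#1}^{s}}
\newcommand{\fr}{\mathfrak f}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}

\title[Positively curved exotic spheres of even dimension]{Positive sectional curvature on exotic spheres of even dimension}
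\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
All smooth homotopy spheres of dimensions $16$, $22$, $24$ and $30$ admit metrics of strictly positive sectional curvature, and a homotopy $18$-sphere admits one exactly when its $\alpha$-invariant vanishes. Positively curved exotic spheres also exist in every dimension $112+144j$ and $122+72j$, $j\ge0$. The examples are obtained by regluing a tube around a fibre of the quaternionic or the octonionic Hopf fibration. Their metrics are given by explicit profiles and use no auxiliary group action. A suspension argument for families of metrics shows that connected sums of the two kinds of examples are again positively curved. A transfer formula and a desuspension of two $v_2$-periodic families identify the smooth structures.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

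We determine which homotopy spheres admit strictly positive sectional curvature in five further dimensions, and we construct positively curved exotic spheres in infinitely many even dimensions. The main geometric step is to twist the octonionic Hopf fibration while keeping the curvature positive.

He, Liu and Yau proved that all homotopy $7$-spheres are positively curved \cite{HLY}. The classification has since been completed in dimensions $8$ and $10$ \cite{GG}, in dimension $9$ \cite{CDNZ,HLY2}, and, by Chen, Deng and Ni, in dimension $13$ \cite{CDN}. In each case Hitchin's $\alpha$-invariant \cite{Hi} is the only obstruction. Other exotic examples are known in dimensions congruent to $3$ modulo $4$ \cite{DHZ,CDZ,GG2,LLY}, and Liu, Liu and Yau obtain strongly positive curvature on many of them \cite{LLY}. These constructions rest on an action of $S^3$. To our knowledge, the only even dimensions in which they have been shown to give exotic spheres are $8$ and $10$.

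Let $d\in\{4,8\}$ and let $\xi$ be an oriented vector bundle of rank $d$ over $S^m$, where $m>d$. Plumb its disk bundle with the $D^m$-bundle over $S^d$ given by a generator of $\pi_{d-1}(\SO(m))\cong\Z$. The boundary is a homotopy sphere $\Sigma(\xi)$ of dimension $n=m+d-1$; see Section~\ref{sec:construction}.

\begin{thmA}
Every sphere $\Sigma(\xi)$ admits a smooth metric of strictly positive sectional curvature. Moreover, for each $n\ge9$ there is a subgroup $\Th_n^+\subset\Th_n$, all of whose elements admit such metrics, which contains every $n$-dimensional $\Sigma(\xi)$ with $m\ge d+2$, for both values of $d$.
\end{thmA}

The second theorem computes Kervaire--Milnor invariants. We use Toda's names for stable classes, and write $x_{2t}=\beta_{9t+1}$ and $x_{2t+1}=\beta_{9t+6/3}$ for the $3$-primary classes $x_j\in\pis{10+72j}$ recalled in Section~\ref{sec:preliminaries}.

\begin{thmB}
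Up to a unit, each class in the following table is the invariant in $\coker J_n$ of a sphere $\Sigma(\xi)$ with the indicated $d$. All these classes are nonzero.
\[
\begin{array}{c|c|c}
n&d&\text{class}\\\hline
16&8&\eta^*\\
18&8&\nu^*\\
22&8&\nu\bar\sigma\\
24&8&\epsilon\eta^*
\end{array}
\qquad
\begin{array}{c|c|c}
n&d&\text{class}\\\hline
22&4&\epsilon\kappa\ \text{or}\ \epsilon\kappa+\nu\bar\sigma\\
30&4&\beta_1^3\\
112+144j&4&\beta_1^2x_1x_{2j}\\
122+72j&4&\beta_1^3x_1x_j
\end{array}
\qquad(j\ge0).
\]
\end{thmB}

In even dimensions this invariant determines the homotopy sphere.

\begin{corC}
Every smooth homotopy sphere of dimension $16$, $22$, $24$ or $30$ admits a metric of strictly positive sectional curvature. A homotopy $18$-sphere admits one if and only if its $\alpha$-invariant is zero.
\end{corC}
\begin{proof}
The groups involved are listed in \eqref{eq:table}. The group $\Th_{16}$ has one nonzero element, and Theorems~A and~B apply to it. For $n=22,24,30$ the spheres of Theorem~B generate $\Th_n$ and lie in $\Th_n^+$. The subgroup $\Th_{18}^+$ contains an element of order eight. The homomorphism $\alpha:\Th_{18}\to\Z/2$ is onto and vanishes on spheres of positive scalar curvature \cite{Hi}. Its kernel has order eight, so it equals $\Th_{18}^+$, and no other sphere is positively curved.
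\end{proof}

The last two entries of the table give the following.

\begin{corD}
For every $j\ge0$ there are exotic spheres of order three, of dimensions $112+144j$ and $122+72j$, with strictly positive sectional curvature.
\end{corD}

The statement one would like to have is that every homotopy sphere with $\alpha=0$ is positively curved. We do not prove it. In particular, this paper does not decide the odd multiples of a generator of $\Th_{11}$ or the exotic $14$-sphere.

\subsection*{The Hopf tube and the smooth structures}
The sphere $\Sigma(\xi)$ is framed bordant to the sphere bundle of $\xi$ whenever the latter carries a suitable framing. Its invariant is then a transfer, which can be evaluated as a product or a Toda bracket. Bracket descriptions of plumbing boundaries, and the description of the exotic $16$-sphere as a plumbing boundary, are due to Frank \cite{Fr}. Composition formulas go back to Schultz \cite{Sch} and are used in \cite{CDN,LLY}. We prove the versions needed here directly.

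The product formula realises $\beta_1y$ for every $3$-primary torsion class $y$ that desuspends to $S^7$. For Corollary~D we desuspend two infinite families of such classes, using the self-maps of Behrens--Pemmaraju \cite{BP} and Belmont--Shimomura \cite{BS}.

\subsection*{The metrics and their relation to earlier work}
Absorbing the curvature of a connection by a small concave fibre radius is the idea of \cite{HLY}. It is developed in \cite{GG,CDN} and extended to sphere bundles in \cite{LLY}. For $d=4$, the existence of a metric on an individual $\Sigma(\xi)$ is essentially contained in \cite[Theorems~A and~C]{LLY}. The new content in dimension $30$ and in Corollary~D is therefore topological.

The case $d=8$ and the subgroup $\Th_n^+$ are the new geometric assertions. Since $S^7$ is not a group, there is no quotient construction to appeal to. We keep the formula for the fibre length in a Cheeger deformation \cite{Ch} and verify positivity from the Clifford relations. Higher dimensions are reached through the Gromoll map \cite{Gr} and slowly varying paths of metrics, a device familiar from scalar and Ricci curvature.

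Section~\ref{sec:preliminaries} collects the quoted results, and Section~\ref{sec:construction} describes the spheres. Theorem~B is proved in Section~\ref{sec:topology} and Theorem~A in Section~\ref{sec:geometry}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Homotopy spheres and stable classes}
The twisted spheres $\Sigma_\phi=D^n\cup_\phi D^n$ define a homomorphism $\pi_0\Diff(S^{n-1})\to\Th_n$. The Kervaire--Milnor homomorphism $\chi_n:\Th_n\to\coker J_n$ takes a sphere to its framed bordism class, for any framing. It is injective for even $n\ge6$ \cite{KM}. We need the following groups \cite{Toda,Mi,Ra,IWX}:
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c|c}
n&16&18&22&24&30\\\hline
\Th_n&\Z/2&\Z/8\oplus\Z/2&\Z/2\oplus\Z/2&\Z/2&\Z/3\\
\text{generators of }\im\chi_n&\eta^*&\nu^*,\ \eta\bar\mu&\nu\bar\sigma,\ \epsilon\kappa&\epsilon\eta^*&\beta_1^3
\end{array}
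\end{equation}
In stem $24$, the product $\epsilon\eta^*$ is detected by $h_1h_4c_0$ in the Adams spectral sequence, and $\im J$ has higher filtration. We also use the brackets \cite{Toda}
\begin{equation}\label{eq:brackets}
\begin{gathered}
\eta^*\in\langle\sigma,2\sigma,\eta\rangle,\qquad
\nu^*\in\langle\sigma,2\sigma,\nu\rangle,\qquad
\bar\sigma\in\langle\sigma,\eta\sigma,\nu\rangle,\\
\epsilon\in\langle\nu,2\nu,\eta\rangle,\qquad
\pm\beta_1\in\langle\alpha_1,\alpha_1,\alpha_1\rangle.
\end{gathered}
\end{equation}
The first has indeterminacy $\im J_{16}$. The second, third and fifth have none. At the prime $2$, the group $\pis{19}$ is generated by $\bar\sigma$ and $\im J_{19}$.

A class in $\pis k$ \emph{desuspends to $S^q$} if it comes from $\pi_{k+q}(S^q)$. The classes $\alpha_1$, $\epsilon$ and $\eta\kappa$ desuspend to $S^3$ \cite{Toda}. If $y$ desuspends to $S^q$, then $y\cdot\im J_q\subset\im J$, by precomposition in $\pi_*(\SO)$.

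\subsection{Periodic classes at the prime three}\label{subsec:periodic}
The following facts are proved in \cite{BP} and \cite[Sections~5 and~6]{BS}. Each of the families $x_{2t}=\beta_{9t+1}$ and $x_{2t+1}=\beta_{9t+6/3}$ has the form
\begin{equation}\label{eq:family}
q\circ w^t\circ f,\qquad w:\Sigma^{144}K\to K,\qquad K=S/(3,v_1^e).
\end{equation}
Here $f$ is a map from a sphere and $q$ is the projection to the top cell. For the first family $e=1$, and for the second $e\le8$. The class $x_j$ has Adams--Novikov filtration two and maps to $\pm\beta_1\Delta^{3j}$ in $\mathit{tmf}$.

In positive filtration, the Adams--Novikov $E_2$-term of $\mathit{tmf}_{(3)}$ agrees with $\mathbb F_3[\beta_1,\Delta]\otimes\Lambda(\alpha_1)$. Its first differential is determined by $d_5\Delta=\pm\alpha_1\beta_1^2$ \cite{Ba}.

\subsection{Hopf fibrations and curvature conventions}\label{subsec:hopf}
Let $\mathbb K$ be the quaternions or the octonions, and $d=\dim\mathbb K$. The Hopf fibration $S^{2d-1}\to S^d(1/2)$ is a Riemannian submersion whose fibres are great spheres. It is the unit sphere bundle of a Euclidean vector bundle with a metric connection $\nabla^0$. We write $h_\circ$ for the unit round metric on any sphere. On $S^{2d-1}$ it splits as $g_H+g_V$.

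Let $A$ be O'Neill's tensor and put $J_UX=A_XU$ for horizontal $X$ and vertical $U$. The total space has curvature $1$ and the base has curvature $4$. Hence $|J_UX|=|U||X|$ and $|A_XY|=|X\wedge Y|$. Since $J_U$ is skew,
\begin{equation}\label{eq:clifford}
J_UJ_V+J_VJ_U=-2\langle U,V\rangle.
\end{equation}

We denote the numerator of the sectional curvature by $\cR(E_1\wedge E_2)$. For horizontal $X,Y$ and vertical $U,V$, the three components of $(X+U)\wedge(Y+V)$ have norms
\[
H=|X\wedge Y|,\qquad M=|X\wedge V-Y\wedge U|,\qquad W=|U\wedge V|.
\]
If a tensor $T_{ijab}$ is skew in the horizontal pair $i,j$ and in the vertical pair $a,b$, expansion gives
\begin{equation}\label{eq:plucker}
\sum T_{ijab}(X_iV_a-Y_iU_a)(X_jV_b-Y_jU_b)=2T(X,Y,U,V)=O(HW).
\end{equation}

\section{The construction}\label{sec:construction}

We describe $\Sigma(\xi)$ twice. The first description is suited to bordism, and the second to curvature.

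\subsection{Regluing a Hopf tube}
The embedding
\[
D^d\times S^{d-1}\longrightarrow S^{2d-1},\qquad (x,u)\longmapsto (u,xu)/\sqrt{1+|x|^2},
\]
is a linear local trivialisation of the Hopf bundle. Multiplying it by a normal disk of $S^{2d-1}$ in $S^n$ gives the \emph{Hopf tube} $D^m\times S^{d-1}\subset S^n$, where $n=m+d-1$. Its core is a great sphere. Its normal framing differs from the constant one by right multiplication with $u$, which is a generator $\lambda$ of $\pi_{d-1}(\SO(m))=\pi_{d-1}(\SO)$. The class $J\lambda$ generates $\pis{d-1}$.

\begin{definition}
Write $S^m=D_+\cup D_-$ and trivialise $\xi$ over $D_-$. Let $C$ be the closure of the complement of the Hopf tube in $S^n$. Put
\[
\Sigma(\xi)=S(\xi)|_{D_+}\cup C,
\]
where both boundaries are identified with $S^{m-1}\times S^{d-1}$.
\end{definition}

Since $C\cong S^{m-1}\times D^d$, this is the result of surgery on a fibre of $S(\xi)$ with framing $\pm\lambda$. It is therefore the plumbing boundary of the introduction. Reflecting the fibre exchanges the two generators $\pm\lambda$, so no generality is lost by fixing one.

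\subsection{Gauge transformations and suspension}
Use the polar angle to write $S^{2d}$, without its poles, as $(0,\pi)\times S^{2d-1}$. This is a sphere bundle over $(0,\pi)\times S^d$. Fix $I=(\pi/6,\pi/4)$. A gauge transformation with compact support in $I\times S^d$ defines a diffeomorphism of $S^{2d}$.

Next let $\phi_{p,s}$, $(p,s)\in[0,1]^{k-1}\times[0,1]$, be diffeomorphisms of $S^q$ which equal the identity near the boundary of the cube. Let $\tau:(-1,1)\to[0,1]$ be smooth, equal to $0$ near $-1$ and to $1$ near $1$. In the coordinates $(-1,1)\times S^q$ on $S^{q+1}$, the formula
\begin{equation}\label{eq:gromoll}
\Phi_p(x,y)=(x,\phi_{p,\tau(x)}y)
\end{equation}
defines the Gromoll map $E:\pi_k\Diff(S^q)\to\pi_{k-1}\Diff(S^{q+1})$. It does not depend on $\tau$.

\begin{lemma}\label{lem:twist}
We have $\Sigma(\xi)=\Sigma_\phi$ for a diffeomorphism $\phi$ of the following kind.
\begin{enumerate}
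\item If $m=d+1$, then $\phi$ is a gauge transformation of $S^{2d-1}\to S^d$.
\item If $m=d+2+k$ with $k\ge0$, then $[\phi]=E^k[\psi]$, where $[\psi]\in\pi_k\Diff(S^{2d})$ is represented by gauge transformations supported in $I\times S^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a clutching map $\theta:D^{m-1}\to\SO(d)$ for $\xi$, equal to the identity near the boundary. Then $S(\xi)|_{D_+}$ is obtained from $[-1,1]\times D^{m-1}\times S^{d-1}$ by cutting along the middle slice and regluing by $\phi(x,u)=(x,\theta(x)u)$. That slice is the Hopf tube in the equator $S^{n-1}$. Extending $\phi$ by the identity gives $\Sigma(\xi)=\Sigma_\phi$, and (1) follows.

For (2), write $D^{m-1}=[0,1]^k\times\bar I\times D^d$ and let $\psi_p$ be the gauge transformation $\theta(p,\cdot)$. Each application of $E$ turns one parameter into a normal coordinate of the tube. After $k$ applications we recover $\phi$.
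\end{proof}

\section{The diffeomorphism types}\label{sec:topology}

There are three steps. We replace $\Sigma(\xi)$ by a framed sphere bundle, evaluate that bundle by the transfer, and then construct the unstable classes to which the formulas will be applied. Framings are stable, and spheres carry their bounding framings unless stated otherwise.

\subsection{A framed model}
The Hopf tube induces a framing $\fr_0$ of $S^{d-1}$. It differs from the bounding framing by $\pm\lambda$ and represents $\pm J\lambda$. Call a stable trivialisation $\fr$ of the vertical tangent bundle $T^v$ of $S(\xi)$ \emph{admissible} if it equals $\fr_0$ on the base fibre. Together with the framing of $S^m$, it defines a class $[\xi,\fr]\in\pis n$.

\begin{lemma}\label{lem:model}
If $\fr$ is admissible, then $\chi_n(\Sigma(\xi))=[\xi,\fr]$ modulo $\im J$.
\end{lemma}
\begin{proof}
We may assume that $\fr$ is constantly $\fr_0$ over $D_-$. Put $U=S(\xi)|_{D_+}$, $U_0=D_+\times S^{d-1}$ and $C'=D_-\times S^{d-1}$, with the induced framings. Give $C$ the framing from $S^n=U_0\cup C$. The four pieces have the same framed boundary, up to orientation. Cutting and pasting in framed bordism gives
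\[
[U\cup C]+[U_0\cup C']=[U\cup C']+[U_0\cup C].
\]
Both $U_0\cup C'=S^m\times S^{d-1}$ and $U_0\cup C=S^n$ bound. The remaining terms are $\Sigma(\xi)$ and $S(\xi)$.
\end{proof}

\subsection{Products and Toda brackets}
Let $\xi_0$ be an oriented bundle of rank $d$ over $S^l$, with projection $\pi:S(\xi_0)\to S^l$. The pair $(T^v,\fr_0)$ defines a class $z$ of rank zero in
\begin{equation}\label{eq:KO}
KO(S(\xi_0),S^{d-1})=\widetilde{KO}(S^l\wedge S^{d-1}_+)=\pi^*\widetilde{KO}(S^l)\oplus\widetilde{KO}(S^{l+d-1}).
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $g:S^m\to S^l$ be a based map, with $m>d$.
\begin{enumerate}
\item If $\fr$ is admissible for $\xi_0$, then $g^*\fr$ is admissible and $[g^*\xi_0,g^*\fr]=\pm[\xi_0,\fr]\cdot g$.
\item Suppose that $z=\pi^*\zeta$, that $g^*\zeta=0$, and that $g=\Sigma\gamma$ is a suspension. Then $g^*\xi_0$ has an admissible framing $\fr$, and $\pm[g^*\xi_0,\fr]\in\langle J\lambda,J\zeta,\gamma\rangle$.
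\end{enumerate}
\end{lemma}
\begin{proof}
In both cases we have a stable isomorphism $T^v\cong\pi^*\zeta\oplus\R^{d-1}$ extending $\fr_0$, with $\zeta=0$ in the first. The fibrewise Pontryagin--Thom collapse gives a stable map
\[
t:\Sigma^{d-1}(S^l)^\zeta\longrightarrow\Sigma^\infty S(\xi_0)_+\longrightarrow S^0.
\]
Its restriction to the bottom cell is the framed fibre, $\pm J\lambda$. A based trivialisation of $g^*\zeta$ gives an admissible framing $\fr$ of $g^*\xi_0$ and a stable map
\[
\tilde g:S^m\longrightarrow\Sigma^\infty S^m_+\simeq(S^m)^{g^*\zeta}\longrightarrow(S^l)^\zeta,
\]
whose first arrow is the inclusion of the reduced summand. The collapse is natural for pullbacks, so $[g^*\xi_0,\fr]=\pm t\circ\tilde g$.

If $\zeta=0$, then $\tilde g$ is $g$ followed by the inclusion of the reduced summand of $\Sigma^\infty S^l_+$. This proves (1).

For (2), the Thom spectrum of a bundle over a suspension $\Sigma Y$ is the cone of a map $\Sigma^\infty Y\to S^0$, naturally in $Y$. Thus $(S^l)^\zeta$ is the cone of $\pm J\zeta$, and $\tilde g$ projects to $\pm\gamma$ on its top cell. So $t\circ\tilde g$ is an extension of $\pm J\lambda$ composed with a coextension of $\pm\gamma$, which is the definition of the bracket.
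\end{proof}

We need the class $\zeta$ in two cases.

\begin{lemma}\label{lem:zeta}
If $\xi_0=TS^d$, then $z=\pi^*\zeta$ with $\zeta=\pm2\lambda$. If $d=8$ and $\xi_0\oplus\R=TS^9$, then $z=\pi^*\zeta$ with $\zeta=\lambda\circ\eta$.
\end{lemma}
\begin{proof}
In both cases $\xi_0$ is stably trivial. Since $T^v\oplus\R=\pi^*\xi_0$, the bounding framing of the fibre would give the zero class in \eqref{eq:KO}. Hence $z$ is the coboundary of $\pm\lambda\in KO^{-1}(S^{d-1})$. Its first component is $\pm\lambda\circ e$, where $e\in\pi_{l-1}(S^{d-1})$ is the attaching map of the $l$-cell of $S(\xi_0)$. This map is the obstruction to a section.

For $TS^d$, the map $e$ has degree $2$ and $\widetilde{KO}(S^{2d-1})=0$. In the second case $e=\eta$, because $S^9$ does not have two independent vector fields. Here $H^7(S(\xi_0);\mathbb Q)\to H^7(S^7;\mathbb Q)$ is onto, so $z$ is torsion. Its component in $\widetilde{KO}(S^{16})=\Z$ therefore vanishes.
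\end{proof}

\subsection{Desuspension at the prime three}
Everything in this subsection is localised at $3$. We use the Goodwillie tower of the identity. Its first stage is stabilisation, and its $i$-th layer is the infinite loop space of $D_iY=(\partial_i\wedge Y^{\wedge i})_{h\Sigma_i}$, where $\partial_i$ is a wedge of spheres of dimension $1-i$. For an odd sphere $S^{2n+1}$, only the layers with $i$ a power of $3$ are nontrivial, and
\begin{equation}\label{eq:D3}
D_3S^{2n+1}\simeq\Sigma^{2n}B_{4n+3}
\end{equation}
\cite{AM}; compare \cite[\S1.5]{Ra}. Here $B=B\Sigma_3$ has one cell in each dimension $4i-1$ and $4i$, $i\ge1$, and $B_k$ is its quotient by the $(k-1)$-skeleton.

The first lemma is a standard range estimate.

\begin{lemma}\label{lem:range}
Let $X=\Sigma X'$ and $Y=\Sigma Y'$ be finite complexes. Suppose that $Y'$ is $(k-2)$-connected, $k\ge3$, and $\dim X\le3k-2$. Then every stable map $X\to Y$ is represented by a map of spaces.
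\end{lemma}
\begin{proof}
The obstructions lie in the stable groups $\{X,\Sigma D_iY\}$, which vanish for $i\ge3$ by connectivity. The obstruction for $i=2$ is the image of the corresponding obstruction for $X'\to Y'$ under $\Sigma D_2Y'\to D_2Y$. This map is induced by the diagonal $S^1\to S^1\wedge S^1$, which is nonequivariantly null. It is therefore null once $2$ is inverted.
\end{proof}

The class $x_1=\beta_{6/3}$ has to be desuspended well below this range.

\begin{lemma}\label{lem:82}
Every element of $\pis{82}$ desuspends to $S^{23}$.
\end{lemma}
\begin{proof}
The ninth and higher layers for $S^{23}$ have no cells below dimension $199$. By \eqref{eq:D3}, it suffices to prove $\pis{82}(B_{47})=0$.

Write $y[k]$ for a class $y$ on the $k$-cell in the Atiyah--Hirzebruch spectral sequence. The $(k+4)$-cell is attached to the $k$-cell by $c_k\alpha_1$, where the action of $P^1$ gives
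\[
c_{4i-1}=2i-1,\qquad c_{4i}=2i\pmod3.
\]
Thus $c_{52},c_{56},c_{59},c_{68},c_{71},c_{75}$ are nonzero, and $c_{60}=0$. Let $\mathbf c\to S\to\mathbf j$ be the fibre sequence for the connective image-of-$J$ spectrum. Through degree $35$, $\pi_*\mathbf c$ consists of copies of $\Z/3$ generated by
\[
\beta_1,\quad\alpha_1\beta_1,\quad\beta_1^2,\quad\alpha_1\beta_1^2,\quad\beta_2,\quad\alpha_1\beta_2,\quad\beta_1^3,
\]
in degrees $10,13,20,23,26,29,30$ \cite{Ra}.

\emph{The group $\mathbf c_{82}(B_{47})$ is zero.} The classes of total degree $82$ are $\beta_1[72]$, $\alpha_1\beta_1^2[59]$, $\beta_2[56]$ and $\beta_1^3[52]$. The differential $d^1$ vanishes in this range, since it is multiplication by $3$. Up to sign,
\[
d^4(\beta_1[72])=\alpha_1\beta_1[68],\qquad
d^4(\beta_1^2[63])=\alpha_1\beta_1^2[59],\qquad
d^4(\beta_2[56])=\alpha_1\beta_2[52].
\]
The class $\alpha_1\beta_1^2[60]$ reaches $E^8$, because $\alpha_1^2=0$, $\pi_{27}\mathbf c=0$ and $c_{60}=0$. As $c_{52}c_{56}\ne0$, its $d^8$ is
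\[
\pm\langle\alpha_1,\alpha_1,\alpha_1\beta_1^2\rangle[52]=\pm\beta_1^3[52].
\]
This removes all four classes.

\emph{The map $\pis{82}(B_{47})\to\mathbf j_{82}(B_{47})$ is zero.} By \cite{Th}, for $i>n$ the group $\mathbf j_{4i-2}(B_{4n+3})$ is cyclic of order $3^{\min\{v_3(i),\,i-n-1\}}$, and a generator is detected by $\alpha_1[4i-5]$ when the group is nonzero. For $i=21$ and $n=11$ this is $\Z/3$, detected by $\alpha_1[79]$. Since $c_{71}c_{75}\ne0$, in stable homotopy we have
\[
d^8(\alpha_1[79])=\pm\langle\alpha_1,\alpha_1,\alpha_1\rangle[71]=\pm\beta_1[71].
\]
The target is nonzero on $E^8$. Indeed it could only be hit earlier by $\beta_1[72]$ or $\alpha_2[75]$, and $3\beta_1=\alpha_1\alpha_2=0$. So the generator does not lift to stable homotopy.

The lemma follows from the exact sequence of $\mathbf c\to S\to\mathbf j$.
\end{proof}

\begin{proposition}\label{prop:seven}
For all $j\ge0$, the classes $\beta_1^2$, $\beta_1x_1x_{2j}$ and $\beta_1^2x_1x_j$ desuspend to $S^7$.
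\end{proposition}
\begin{proof}
Apply Spanier--Whitehead duality to \eqref{eq:family}. Each family then takes the form $\pm\bar x\circ w^t\circ i$. Here $K$ is a spectrum with cells in dimensions between $0$ and $34$, the map $w$ is a self-map of degree $144$, $i$ is the inclusion of the bottom cell, and $\bar x:\Sigma^aK\to S^0$ with $a=10$ or $82$.

Lemma~\ref{lem:range} realises $w:\Sigma^{k+144}K\to\Sigma^kK$ as a map of spaces for all $k\ge90$. It also realises $\bar x:\Sigma^{109+a}K\to S^{109}$ and $\beta_1:S^{17}\to S^7$. Thus every $x_j$ desuspends to $S^{109}$. With Lemma~\ref{lem:82} we obtain maps
\[
S^{119+72j}\xrightarrow{\ x_j\ }S^{109}\xrightarrow{\ x_1\ }S^{27}\xrightarrow{\ \beta_1\ }S^{17}\xrightarrow{\ \beta_1\ }S^7,
\]
which give the first and third assertions.

For the family $x_{2j}$, the spectrum $K$ is the cone of a map $\Sigma^4S/3\to S/3$. Lemma~\ref{lem:range} with $k=4$ shows that $\Sigma^4K$ is a space $K_4$, of dimension $10$. The same lemma realises $\bar x:S^{23}\wedge K_4\to S^{17}$. Using $x_1:S^{105}\to S^{23}$, form
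\[
S^{109+144j}\xrightarrow{\ w^j\circ i\ }S^{105}\wedge K_4\xrightarrow{\ x_1\wedge1\ }S^{23}\wedge K_4\xrightarrow{\ \bar x\ }S^{17}\xrightarrow{\ \beta_1\ }S^7.
\]
Its stable class is $\pm\beta_1x_1x_{2j}$.
\end{proof}

Nonvanishing results for such products are due to Shimomura \cite{Shi} and to Carrick and Davies \cite{CD,Da}. We include the short argument for the case we use.

\begin{lemma}\label{lem:nonzero}
A product of at most five classes $x_j$ is nonzero.
\end{lemma}
\begin{proof}
A product of $k\le5$ factors is represented by a permanent cycle in Adams--Novikov filtration $2k$. By Section~\ref{subsec:periodic}, this cycle maps to a class $\pm\beta_1^k\Delta^{3N}$ for $\mathit{tmf}$. That class is not a $d_5$-boundary, since all $d_5$-boundaries there are divisible by $\alpha_1$. So the cycle is nonzero on $E_9$ for the sphere. The only remaining differential that could hit it is a $d_9$ from the $1$-line, when $k=5$. At an odd prime the $1$-line consists of permanent cycles \cite{Ra}.
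\end{proof}

\subsection{Proof of Theorem B}
By Lemma~\ref{lem:model} it suffices to compute classes $[\xi,\fr]$. We work up to units. At the prime $2$, $J\lambda$ is $\nu$ for $d=4$ and $\sigma$ for $d=8$.

\emph{Dimensions $16$, $18$ and $24$.} Take $\xi_0=TS^8$ and $\gamma=\eta$ or $\nu$ on $S^7$. Then $g^*\zeta=0$, because $\pi_8(\SO)=\Z/2$ and $\pi_{10}(\SO)=0$. Lemmas~\ref{lem:transfer}(2) and~\ref{lem:zeta} give bundles over $S^9$ and $S^{11}$ with classes in $\langle\sigma,2\sigma,\eta\rangle$ and $\langle\sigma,2\sigma,\nu\rangle$. By \eqref{eq:brackets} these are $\eta^*$ and $\nu^*$ modulo $\im J$. Pulling the first bundle back along $\epsilon:S^{17}\to S^9$ gives $\epsilon\eta^*$ modulo $\im J$, by Lemma~\ref{lem:transfer}(1).

\emph{Dimension $22$.} Take the rank eight bundle over $S^9$ from Lemma~\ref{lem:zeta} and $\gamma=\nu$ on $S^8$. Then $g^*\zeta=\lambda\circ\eta\circ\nu$ is torsion in $\pi_{11}(\SO)=\Z$, hence zero. We obtain a bundle over $S^{12}$ with class $\bar\sigma\in\langle\sigma,\eta\sigma,\nu\rangle$. Its pullback along $\nu:S^{15}\to S^{12}$ has class $\nu\bar\sigma$.

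Next take $\xi_0=TS^4$ and let $\gamma\in\pi_{18}(S^3)$ represent $\eta\kappa$. Since $\pi_{18}(\SO)=0$, we obtain a bundle over $S^{19}$ with class in $\langle\nu,2\nu,\eta\kappa\rangle$. This bracket contains $\langle\nu,2\nu,\eta\rangle\kappa$, and hence $\epsilon\kappa$. Its indeterminacy is $\nu\pis{19}+\eta\kappa\,\pis7=\{0,\nu\bar\sigma\}$, because the products with $\im J$ lie in $\im J_{22}=0$.

\emph{The classes of order three.} Take $\xi_0=TS^4$ and $\gamma=\alpha_1\in\pi_6(S^3)$. Since $\pi_6(\SO)=0$, we obtain a bundle over $S^7$ whose class has $3$-primary component $\pm\langle\alpha_1,\alpha_1,\alpha_1\rangle=\pm\beta_1$. Its pullback along a $3$-primary class $y\in\pi_m(S^7)$, $m>7$, has class $\pm\beta_1y$. Proposition~\ref{prop:seven} gives the last three entries of the table. They are nonzero by Lemma~\ref{lem:nonzero}, and $\im J$ has no $3$-torsion in even stems. The other entries are nonzero by \eqref{eq:table}. \qed

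Taking $y=\alpha_1$ in the last paragraph recovers the exotic $13$-sphere of \cite{CDN}.

\section{The positively curved metrics}\label{sec:geometry}

We first work in dimension $2d$, with metrics of the form
\begin{equation}\label{eq:metric}
g=dt^2+F(t)^2g_H+r(t)^2g_V.
\end{equation}
The connection defining the horizontal spaces will be arbitrary over $I\times S^d$ and equal to $\nabla^0$ elsewhere. We estimate the curvature in these two regions separately and then choose $F$ and $r$. The last step raises the dimension.

\subsection{Sphere bundles with small fibres}
Let $N$ be a Riemannian manifold and $r$ a positive function on it. On the unit sphere bundle of a Euclidean vector bundle with a metric connection, consider the metric $g_N+r^2g_V$. Put $\vartheta=d\log r$. Regard the curvature $\Omega$ of the connection as a two-form with values in Killing fields of the unit fibre. Let $T_{ijab}$ be the covariant derivative of $\Omega_{ij}$ along the unit fibre; it is skew in both pairs of indices. In orthonormal frames, O'Neill's equations \cite[9.28]{Be} read
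\begin{equation}\label{eq:blocks}
\begin{aligned}
\cR(X\wedge Y)&=\cR_N(X\wedge Y)-\tfrac34r^2|\Omega(X,Y)|^2,\\
\cR(U\wedge V)&=(r^{-2}-|\vartheta|^2)|U\wedge V|^2,\\
R_{ia,jb}&=-r^{-1}(\Hess r)_{ij}\delta_{ab}+\tfrac14r^2\textstyle\sum_l\Omega^b_{il}\Omega^a_{jl}-\tfrac12T_{ijab},\\
R_{ij,ab}&=R_{ia,jb}-R_{ib,ja},\\
R_{ij,la}&=r\,(1*D\Omega+\vartheta*\Omega),\qquad R_{ia,bc}=r\,\vartheta*\Omega.
\end{aligned}
\end{equation}
A star denotes a contraction with constant coefficients. These are written out in \cite[(2.3)--(2.8)]{LLY}, but we do not need them.

The next lemma is the estimate of \cite{HLY}, in the form for sphere bundles given in \cite[Proposition~2.1]{LLY}.

\begin{lemma}\label{lem:small}
Let $N$ be compact, possibly with boundary, with sectional curvature at least $1$. Fix a compact family of metric connections. There is $\Lambda>0$ such that, for every function $u$ with $\Hess u\ge\Lambda g_N$ and all sufficiently small $\ve>0$, the radius defined by $r^{-2}=\ve^{-2}+u$ gives positive sectional curvature for every connection in the family.
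\end{lemma}
\begin{proof}
We have
\[
r=\ve+O(\ve^3),\qquad\vartheta=O(\ve^2),\qquad-r^{-1}\Hess r=\tfrac12\ve^2\Hess u+O(\ve^4).
\]
By \eqref{eq:plucker}, the tensor $T$ contributes only a term $O(HW)$. Hence \eqref{eq:blocks} bounds the numerator of any plane from below by
\begin{multline*}
(1-C\ve^2)H^2+\ve^2(\tfrac12\Lambda-C_0-C\ve^2)M^2+(\ve^{-2}-C)W^2\\
-\ve(C_0+C\ve^2)HM-CHW-C\ve^3MW.
\end{multline*}
The constant $C_0$ depends only on $N$ and the connections, while $C$ may also depend on $u$. In the variables $H$, $\tilde M=\ve M$ and $\tilde W=W/\ve$, this form converges as $\ve\to0$ to
\[
H^2+(\tfrac12\Lambda-C_0)\tilde M^2+\tilde W^2-C_0H\tilde M.
\]
The limit is positive definite for $\Lambda=2C_0+C_0^2+2$.
\end{proof}

\subsection{The Hopf connection and all two-planes}
For the connection $\nabla^0$ we need an estimate which remains valid at the poles, where the fibres are not small compared with the base. Put
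\[
s=r^2/F^2,\qquad a=F'/F,\qquad b=r'/r.
\]
Every tangent plane has a basis $c\,\partial_t+X+U$, $Y+V$. Put $Z=|c||V|$. The squared norm of the corresponding bivector is $c^2|Y|^2+Z^2+H^2+M^2+W^2$.

\begin{lemma}\label{lem:hopf}
Let $r^{-2}=F^{-2}+w$, where $w=w(t)>0$. For the connection $\nabla^0$, the metric \eqref{eq:metric} satisfies
\begin{equation}\label{eq:hopf}
\cR\ge-\frac{F''}Fc^2|Y|^2+\frac{1-F'^2}{F^2}H^2+P_1M^2+P_2Z^2+P_3W^2,
\end{equation}
where
\[
P_1=r^2\Bigl(\frac{1-F'^2}{F^4}+\frac{F'w'}{2F}\Bigr),\qquad
P_2=r^2\Bigl(-\frac{F''}{F^3}+\frac{w''}2-\frac{3w'^2}{4w}\Bigr),\qquad
P_3=\frac{(1-s)^3}{sF^2}+\frac{s^2}{F^2}-b^2.
\]
\end{lemma}
\begin{proof}
We compute the curvature of a slice, add the radial terms, and then bound the two cross terms together. Horizontal and vertical vectors are identified with the vectors of the same direction and length for $h_\circ$.

\emph{The slices.} Apply \eqref{eq:blocks} to $g_H+s\,g_V$ on $S^{2d-1}$. Put
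\[
\omega(X,Y,U,V)=\tfrac12\bigl(\langle J_UX,J_VY\rangle-\langle J_VX,J_UY\rangle\bigr).
\]
By \eqref{eq:clifford}, $\frac14\sum_l\Omega^b_{il}\Omega^a_{jl}=\delta_{ij}\delta_{ab}-\omega_{ijab}$. For $s=1$ the metric is round. This forces $-\frac12T=\omega$, and it forces the blocks in the last line of \eqref{eq:blocks} to vanish. Thus
\[
R_{ia,jb}=s\,\delta_{ij}\delta_{ab}+(1-s)\omega_{ijab},\qquad R_{ij,ab}=2(1-s)\omega_{ijab}.
\]
Using \eqref{eq:plucker} and $|\Omega(X,Y)|=2H$, the numerator for $g_H+s\,g_V$ is
\[
(4-3s)H^2+sM^2+s^{-1}W^2+6(1-s)\,\omega(X,Y,U,V).
\]

\emph{The radial terms.} The shape operator of a slice is $a+(b-a)\mathcal V$, where $\mathcal V$ is the vertical projection. The fibres are totally geodesic in the slice. So $\nabla\mathcal V$ vanishes in vertical directions, and its only other components are $\langle(\nabla_X\mathcal V)Y,U\rangle=-\langle A_XY,U\rangle$. The Codazzi term is therefore $\pm6c(a-b)\langle A_XY,V\rangle$. The tensor $A$ of the slice is $\sqrt s/F$ times that of the round metric. Together with the Gauss equation and the radial curvatures, this gives
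\begin{equation}\label{eq:exact}
\begin{aligned}
\cR={}&-\frac{F''}Fc^2|Y|^2-\frac{r''}rZ^2+\frac{4-3s-F'^2}{F^2}H^2+\Bigl(\frac s{F^2}-ab\Bigr)M^2+\Bigl(\frac1{r^2}-b^2\Bigr)W^2\\
&+\frac{6(1-s)}{F^2}\,\omega(X,Y,U,V)\pm\frac{6\sqrt s\,(a-b)}F\,c\,\langle J_VX,Y\rangle.
\end{aligned}
\end{equation}

\emph{The cross terms.} Choose orthonormal vertical vectors $u,v$ such that $V=|V|v$ and $U\wedge V=W\,u\wedge v$. Then $\omega(X,Y,U,V)=-W\langle J_vJ_uX,Y\rangle$. By \eqref{eq:clifford}, the vectors $X$, $J_vX$ and $J_vJ_uX$ are orthogonal and have equal length. Bessel's inequality gives
\[
\langle J_vJ_uX,Y\rangle^2+\langle J_vX,Y\rangle^2\le H^2.
\]
Since $0<s<1$, the second line of \eqref{eq:exact} is therefore at most
\[
\frac{6H}F\Bigl(\frac{(1-s)^2}{F^2}W^2+s(a-b)^2Z^2\Bigr)^{1/2}
\le\frac{3(1-s)}{F^2}(H^2+W^2)+\frac{3s(a-b)^2}{1-s}Z^2
\]
in absolute value. This proves \eqref{eq:hopf} with
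\[
P_1=\frac s{F^2}-ab,\qquad P_2=-\frac{r''}r-\frac{3s(a-b)^2}{1-s},\qquad P_3=\frac1{sF^2}-b^2-\frac{3(1-s)}{F^2}.
\]
Differentiating $r^{-2}=F^{-2}+w$ gives
\[
1-s=r^2w,\qquad b=sa-\tfrac12r^2w',\qquad-\frac{r''}r=3sa^2-s\frac{F''}F+\tfrac12r^2w''-3b^2.
\]
The stated expressions follow from these and from the identity
\[
sa^2-b^2-\frac{s(a-b)^2}{1-s}=-\frac{(sa-b)^2}{1-s}.\qedhere
\]
\end{proof}

Suppose now that $dt^2+F^2h_\circ$ is a smooth metric on $S^{2d}$ with sectional curvature at least $k_0>0$. Thus $-F''/F\ge k_0$ and $(1-F'^2)/F^2\ge k_0$. Where $w$ is constant we have $b=sa$, and Lemma~\ref{lem:hopf} gives
\begin{equation}\label{eq:constant}
\sec_g\ge s^2k_0.
\end{equation}
This also holds for $w=0$, when $g=dt^2+F^2h_\circ$.

If $w$ is constant near a pole, then $g$ is smooth there. To see this, measure $t$ from the pole and write
\[
g=dt^2+F^2h_\circ-\frac{wF^4}{1+wF^2}\,g_V.
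\]
The coefficient of $g_V$ is $t^4$ times a smooth even function. On $\R^{2d}$ the tensor $t^4h_\circ$ is polynomial. So is $t^4g_H=\frac14(|dQ|^2-d(t^2)^2)$, where $Q:\R^{2d}\to\R^{d+1}$ is the quadratic Hopf map. Hence $t^4g_V$ is polynomial as well. The bound \eqref{eq:constant} extends to the pole by continuity.

\subsection{The choice of the profiles}

\begin{proposition}\label{prop:twist}
Consider a Euclidean bundle of rank $d$ over $(0,\pi)\times S^d$, identified with the Hopf bundle outside a compact subset of $I\times S^d$. Fix a compact family of metric connections $\nabla$ which equal $\nabla^0$ outside that subset. There are profiles $F,r$ with the following properties.
\begin{enumerate}
\item For every $\nabla$ in the family, \eqref{eq:metric} is a smooth metric $g_\nabla$ of positive sectional curvature on the closed manifold obtained by adding the two poles.
\item The metric $g_{\nabla^0}$ on $S^{2d}$ is joined to $h_\circ$ by a path of positively curved metrics.
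\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The function $F$.} Let $\ell(\varphi)$ be a smooth nondecreasing function of the polar angle, equal to $1$ on $[0,\pi/3]$ and to a constant $\ell_0\ge1$ on $[\pi/2,\pi]$. Define $t$ and $F$ by
\[
dt=D\,d\varphi,\qquad D=(\cos^2\varphi+\ell^2\sin^2\varphi)^{1/2},\qquad F=\sin\varphi.
\]
Then $dt^2+F^2h_\circ$ is the metric of a hypersurface of revolution, whose profile has slope $\cot\varphi/\ell(\varphi)$. This slope has negative derivative, and near each pole the hypersurface is an ellipsoid. So the metric is smooth and positively curved. For $\varphi\le\pi/3$ we have $t=\varphi$, whatever the value of $\ell_0$. For $\varphi\ge\pi/2$,
\begin{equation}\label{eq:needle}
\frac{F^3|F'|}{1-F'^2}=\frac{D\,|\cos\varphi|\sin\varphi}{\ell_0^2}\le\frac1{\ell_0}.
\end{equation}

\emph{The function $r$.} We set $r^{-2}=F^{-2}+\ve^{-2}+\Psi(t)$. The base $N=\bar I\times S^d$, with metric $dt^2+\sin^2t\,g_H$, has sectional curvature at least $1$. Let $\Lambda$ be the constant of Lemma~\ref{lem:small}. Choose $\Psi$ on $[0,\pi/3]$ to be convex, zero near $0$ and affine near $\pi/3$. Take $\Psi'$ and $\Psi''$ so large on $\bar I$ that
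\[
\Hess(F^{-2}+\Psi)\ge\Lambda g_N.
\]
This is possible because $\Hess\Psi$ has eigenvalues $\Psi''$ and $\Psi'\cot t$. Let $L$ be the slope of $\Psi$ at $\pi/3$. Only now choose $\ell_0>L$.

Continue $\Psi$ with slope $L$ up to $\varphi=\pi/2$. The integral of $|F''|/F^3$ diverges at the pole $\varphi=\pi$. Hence there is a smooth function $\psi$, compactly supported in $\{\pi/2<\varphi<\pi\}$, with
\[
0\le\psi<2|F''|/F^3,\qquad\int\psi\,dt=L.
\]
Put $\Psi''=-\psi$ on this half. Then $\Psi\ge0$, $0\le\Psi'\le L$, and $\Psi$ is constant near both poles. Between the poles,
\begin{equation}\label{eq:targets}
\frac{1-F'^2}{F^4}+\frac{F'\Psi'}{2F}>0,\qquad-\frac{F''}{F^3}+\frac{\Psi''}2>0.
\end{equation}
For $\varphi\le\pi/2$ this follows from $F',\Psi',\Psi''\ge0$. For $\varphi\ge\pi/2$ it follows from \eqref{eq:needle} and the choice of $\psi$.

\emph{The parameter $\ve$.} Near the poles, \eqref{eq:constant} applies for every $\ve$. On the remaining compact interval, put $w=\ve^{-2}+\Psi$ and let $\ve\to0$. Then $P_1/r^2$ and $P_2/r^2$ converge uniformly to the two expressions in \eqref{eq:targets}, and $P_3\to+\infty$. So for small $\ve$ the curvature is positive wherever the connection is $\nabla^0$. Over $\bar I\times S^d$ it is positive for all connections in the family, by Lemma~\ref{lem:small}. This proves (1).

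The inequalities \eqref{eq:targets} also hold for $\tau\Psi$, $0\le\tau\le1$, so we can choose $\ve$ to work for all these functions with the connection $\nabla^0$. First deform $\Psi$ to zero. Then decrease the constant $w=\ve^{-2}$ to zero, using \eqref{eq:constant}. Finally deform $\ell$ linearly to $1$. This proves (2).
\end{proof}

\subsection{Slowly varying paths of metrics}
Fix a smooth function $\tau_0:\R\to[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For a smooth path $h_s$, $0\le s\le1$, of metrics on $S^q$, $q\ge2$, define a metric on $(-1,1)\times S^q$ by
\[
G[h]=(1+f_x^2)\,dx^2+f^2h_{\tau(x)},\qquad f=\ve\sqrt{1-x^2},\qquad\tau(x)=\tau_0(\delta\operatorname{artanh}x).
\]
For the constant path $h_\circ$ this is the metric of an ellipsoid.

\begin{lemma}\label{lem:slow}
Fix a compact smooth family of paths of positively curved metrics whose endpoints have constant curvature $1$. If $\delta$ and then $\ve$ are sufficiently small, all the metrics $G[h]$ have positive sectional curvature.
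\end{lemma}
\begin{proof}
Outside the compact interval $|\operatorname{artanh}x|\le1/\delta$, the metric is isometric to part of the ellipsoid. On that interval put $\rho=(1-x^2)^{-1}$. Then
\[
|f_x/f|\le\rho,\qquad-f_{xx}/f=\rho^2,\qquad|\tau_x|\le C\delta\rho,\qquad|\tau_{xx}|\le C\delta\rho^2,
\]
where constants $C$ are independent of $\delta\le1$ and $\ve$. For fixed $\delta$, the arc length $t$ converges smoothly to $x$ on this interval as $\ve\to0$.

The shape operator of a slice is $S=f_t/f+\frac12h^{-1}\partial_th$. For small $\delta$ and then small $\ve$, the radial curvature operator $-\partial_tS-S^2$ is at least $\rho^2/2$. Let $k_0>0$ be a lower bound for the curvature of all the $h_s$. By the Gauss equation, planes tangent to a slice have curvature at least $k_0/f^2-C\rho^2$, which exceeds $k_0/(2f^2)$ for small $\ve$. The scalar part of $S$ is parallel along a slice, so the Codazzi tensor has norm at most $C\delta\rho/f$.

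A decomposable bivector has the form $\partial_t\wedge Y+\Xi$ with $\Xi$ decomposable and tangent to the slice. Its numerator is at least
\[
\frac{\rho^2}2|Y|^2+\frac{k_0}{2f^2}|\Xi|^2-\frac{C\delta\rho}f|Y||\Xi|.
\]
This is positive definite when $C\delta<\sqrt{k_0}$.
\end{proof}

Let $\mathcal P(S^q)$ be the space of positively curved metrics on $S^q$. Let $\mathcal N_k(q)\subset\pi_k\Diff(S^q)$ consist of the classes that become trivial under the orbit map
\[
\Diff(S^q)\longrightarrow\mathcal P(S^q),\qquad\phi\longmapsto\phi^*h_\circ.
\]
The definition is unchanged if $h_\circ$ is replaced by another metric in its path component. The set $\mathcal N_0(q)$ is the stabiliser of that component, so it is a subgroup.

\begin{proposition}\label{prop:suspension}
If $[\phi]\in\mathcal N_0(q)$, then $\Sigma_\phi$ admits positive sectional curvature. For $k\ge1$ we have $E(\mathcal N_k(q))\subset\mathcal N_{k-1}(q+1)$.
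\end{proposition}
\begin{proof}
For the first assertion, choose a smooth path $h_s$ in $\mathcal P(S^q)$ from $h_\circ$ to $\phi^*h_\circ$. The metric $G[h]$ closes up by two ellipsoidal caps whose markings differ by $\phi$. It is therefore a smooth metric on $\Sigma_\phi$, and Lemma~\ref{lem:slow} applies.

For the second, let $\phi_{p,s}$ represent a class in $\mathcal N_k(q)$, and let $\Phi_p$ be as in \eqref{eq:gromoll}. Choose a smooth homotopy in $\mathcal P(S^q)$ from the constant family $h_\circ$ to $\phi_{p,s}^*h_\circ$, relative to the boundary of the cube. Applying $G$ in the variable $s$ deforms $G[h_\circ]$ to $G[\phi_{p,\cdot}^*h_\circ]$.

The latter metric differs from $\Phi_p^*G[h_\circ]$ by terms involving $dx$. To pass from one to the other, put
\[
\Phi_{p,v}(x,y)=(x,\phi_{p,v\tau(x)}y),\qquad h^{p,v}_s=(\phi_{p,s}\circ\phi_{p,vs}^{-1})^*h_\circ,\qquad0\le v\le1.
\]
The metric $\Phi_{p,v}^*G[h^{p,v}]$ equals $G[h_\circ]$ near $x=\pm1$, so it is smooth on $S^{q+1}$. It equals $G[\phi_{p,\cdot}^*h_\circ]$ for $v=0$ and $\Phi_p^*G[h_\circ]$ for $v=1$.

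By Lemma~\ref{lem:slow}, one choice of $\delta$ and $\ve$ makes both deformations positively curved. Both are constant for $p$ on the boundary of its cube. Hence $p\mapsto\Phi_p^*G[h_\circ]$ is null-homotopic in $\mathcal P(S^{q+1})$. Finally, $G[h_\circ]$ is joined to the round metric through ellipsoids.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem A]
Define $\Th_n^+$ to be the image of $\mathcal N_0(n-1)$ in $\Th_n$. It is a subgroup, and its elements are positively curved by Proposition~\ref{prop:suspension}.

Suppose first that $m=d+1$. By Lemma~\ref{lem:twist}(1), $\Sigma(\xi)$ is obtained from $S^{2d}$ by cutting the Hopf bundle along $\{t_0\}\times S^d$, $t_0\in I$, and regluing by a gauge transformation. A partition of unity gives a metric connection on the new bundle which equals $\nabla^0$ outside a compact subset of $I\times S^d$. Proposition~\ref{prop:twist}(1) provides the metric.

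Now let $m=d+2+k$, and let $\psi_p$ be the family in Lemma~\ref{lem:twist}(2). Apply Proposition~\ref{prop:twist} to the compact family of connections
\[
\nabla^{p,v}=(1-v)\nabla^0+v\,\psi_p^*\nabla^0,\qquad0\le v\le1.
\]
Since $\psi_p^*g_{\nabla^0}=g_{\psi_p^*\nabla^0}$, the metrics $g_{\nabla^{p,v}}$ form a null-homotopy of $p\mapsto\psi_p^*g_{\nabla^0}$ in $\mathcal P(S^{2d})$. Proposition~\ref{prop:twist}(2) then gives $[\psi]\in\mathcal N_k(2d)$. By Proposition~\ref{prop:suspension}, $E^k[\psi]$ lies in $\mathcal N_0(2d+k)=\mathcal N_0(n-1)$. Its twisted sphere is $\Sigma(\xi)$, so $\Sigma(\xi)\in\Th_n^+$.
\end{proof}

\end{document}
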